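\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbV{\mathbb{V}}
\def\bbZ{\mathbb{Z}}
\def\bfS{\mathbf{S}}
\def\bfO{\mathbf{O}}
\def\bfD{\mathbf{D}}
\def\bfK{\mathbf{K}}
\def\frakh{\mathfrak{h}}
\def\calZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\uH{\underline{H}}
\def\Hom{\operatorname{Hom}\nolimits}
\def\End{\operatorname{End}\nolimits}
\def\Ker{\operatorname{Ker}\nolimits}
\def\gr{\operatorname{gr}\nolimits}
\def\sgn{\operatorname{sgn}\nolimits}

\title[Hodge theory of Bruhat intervals]
{Hodge theory of Bruhat intervals and Koszul duality for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

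\begin{document}

\begin{abstract}
We prove the hard Lefschetz theorem and the Hodge-Riemann relations for every Bruhat interval in every Coxeter group. More generally, we prove them for the multiplicity spaces of the image of a simple object of the category O by an indecomposable projective functor. The main new ingredient is a comparison of two dualities through Koszul duality. As applications, the $Z$-polynomials of all Bruhat intervals, and the structure constants mixing the two Kazhdan-Lusztig bases, are unimodal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The aim of this paper is to attach to each Bruhat interval $[x,y]$ in a Coxeter group a graded vector space which satisfies the hard Lefschetz theorem and the Hodge-Riemann relations. For $x=e$ this was done by Elias and Williamson \cite{EW1}.

Our motivation comes from the work of Shan, Varagnolo and Vasserot \cite{SVV} on Koszul duality for affine Kac-Moody algebras. In a truncated regular block of negative level, the tilting modules $T_y$ are governed by finite dimensional Schubert varieties, and the projective modules $P_x$ by finite codimensional ones. The space $\Hom(P_x,T_y)$ involves one variety of each kind. Its graded dimension is that of the intersection cohomology of their intersection, a Richardson variety. By \cite{ARV}, \cite{RV}, this category O makes sense for any Coxeter group, although there is no variety in general. The Hodge theory of the finite dimensional side is developed in \cite{EW1}, \cite{Wi}, \cite{EW3}. Here we treat the finite codimensional side.

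Our main theorem says that the multiplicity space of a simple object in $\theta_yL_z$ has the Hodge-Riemann property for the action of any regular dominant weight. Here $L_z$ is simple and $\theta_y$ is an indecomposable projective functor. The case $z=e$ is that of $\Hom(P_x,T_y)$.

Let us say which cases were accessible before. For a finite Coxeter group the longest element exchanges the two sides, and the theorem is essentially the main result of \cite{EW3}. For crystallographic groups one can use geometry, see \cite{BG} for the monodromy of $\theta_yL_z$ and \cite{Pr} for Richardson varieties. We claim no new numerical result in these two cases. The new cases are the infinite non-crystallographic groups, for which neither method applies.

The main difficulty is that, in an infinite group, finite codimensional objects are not built from a point by successive $\mathbb P^1$-bundles. So the induction of \cite{EW1} does not determine the sign of the form on the middle layer of a wall-crossed simple module. We read this sign on the other side of the Koszul duality of Riche and Vay \cite{RV}. This requires a compatibility between Koszul duality and the invariant forms. We deduce it from a rigidity property of anti-involutions and from a computation of monodromy.

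Once this sign is known, our argument follows the pattern of \cite{dCM}, \cite{EW1}. In particular, the use of Rouquier complexes in place of the weak Lefschetz theorem is due to Elias and Williamson. Their deformation of the Lefschetz operator is replaced by a passage through a singular weight.

The paper is organized as follows. Section \ref{sec:2} contains generalities on Lefschetz spaces and Soergel bimodules, and the rigidity property. In Section \ref{sec:3} we introduce the category O and state the main theorem. The signs of the wall-crossing functors are computed in Section \ref{sec:4}. The main theorem is proved in Section \ref{sec:5}.

Finally, in Section \ref{sec:6} we give applications to Kazhdan-Lusztig polynomials. The $Z$-polynomial of any Bruhat interval is unimodal, and its successive differences dominate both the Kazhdan-Lusztig polynomial and the inverse one. The structure constants considered by Dyer and Lehrer \cite{DL} are sums of quantum integers in any Coxeter group.

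\section{Preliminaries on Lefschetz spaces and Soergel bimodules}\label{sec:2}

\subsection{Lefschetz spaces}
A \emph{Lefschetz space} is a finite dimensional graded $\bbR$-vector space $H$ with a non-degenerate symmetric form which pairs $H^i$ with $H^{-i}$, and with a self-adjoint operator $L$ of degree $2$. We say that $L$ satisfies \emph{hard Lefschetz} if $L^i:H^{-i}\to H^i$ is invertible for each $i\geqslant 0$. We say that $L$ \emph{polarizes $H$ with index $n$} if, in addition,
\begin{itemize}
\item $H^i=0$ unless $i\equiv n$ modulo $2$,
\item for each $i\geqslant 0$ with $i\equiv n$, the form $\langle a,L^ib\rangle$ on $H^{-i}\cap\Ker L^{i+1}$ is definite of sign $(-1)^{(n-i)/2}$.
\end{itemize}

The following facts are standard, see \cite[sec.~2, 5]{EW1}. Being polarized is an open condition on the form and the operator. It is constant in a connected family of Lefschetz spaces which all satisfy hard Lefschetz. It passes to $L$-stable orthogonal summands. A tensor product of polarized spaces is polarized, and the indices add up.

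\begin{lemma}\label{lem:weak}
Let $H$, $H'$ be Lefschetz spaces with $H'$ polarized. Let $d:H\to H'$ be a map of degree $1$ which commutes with $L$, is injective in negative degrees, and satisfies $\langle da,db\rangle=\langle a,Lb\rangle$. Then $H$ satisfies hard Lefschetz.
\end{lemma}

\begin{proof}
Let $a\in H^{-i}$ with $i>0$ and $L^ia=0$. The vector $da$ has degree $1-i$ and is killed by $L^i$. Further, we have $\langle da,L^{i-1}da\rangle=\langle a,L^ia\rangle=0$. Hence $da=0$, so $a=0$.
\end{proof}

\subsection{Soergel bimodules}\label{sec:soergel}
Let $(W,S)$ be a Coxeter system with $S$ finite, length function $\ell$ and Bruhat order $\leqslant$. Let $\frakh$ be the real reflection faithful representation used in \cite{So}, \cite{EW1}. The simple roots $\alpha_s\in\frakh^*$ are linearly independent, so are the simple coroots $\check\alpha_s\in\frakh$, and this realization is isomorphic to its dual. A weight $\lambda\in\frakh^*$ is \emph{regular dominant} if $\langle\lambda,\check\alpha_s\rangle>0$ for all $s$. It is \emph{$s$-singular} if $\langle\lambda,\check\alpha_s\rangle=0$ and $\langle\lambda,\check\alpha_t\rangle>0$ for all $t\neq s$.

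Any Coxeter system is a standard parabolic subsystem of one such that
\begin{equation}\label{eq:r}
\text{there is $r\in S$ with $m_{rs}=3$ for all $s\neq r$.}
\end{equation}
Our statements pass to standard parabolic subgroups, whose categories are full subcategories of the ones below. So we'll assume that \eqref{eq:r} holds.

Let $R$ be the symmetric algebra of $\frakh^*$, with $\frakh^*$ in degree $2$. Let $\bfS$ be the monoidal category of Soergel bimodules. We write $BB'=B\otimes_RB'$ and $B(1)^i=B^{i+1}$. The indecomposable objects are the $B_w(k)$ with $w\in W$, $k\in\bbZ$. The graded spaces $\Hom^\bullet(B,B')$ are free as left and as right $R$-modules.

Let $D$ be the duality of $\bfS$, i.e., the vertical flip in \cite{EW2}. It is monoidal and $D(B(1))=(DB)(-1)$. In a category with a duality, a \emph{form} on an object $M$ is a symmetric isomorphism $M\to DM$, and $f^*$ is the adjoint of a morphism $f$ between objects with forms. Forms on $B$ and $B'$ yield a form on $BB'$. The functor $B\mapsto BB_s$ is self-adjoint. The multiplication map $\eps:B_s\to R(1)$ satisfies
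\begin{equation}\label{eq:dot}
\eps\eps^*=\alpha_s,\qquad
B_s\cdot\lambda=(s\lambda)\cdot B_s+\langle\lambda,\check\alpha_s\rangle\,\eps^*\eps.
\end{equation}
Here $B\cdot\lambda$ and $\lambda\cdot B$ are the right and the left multiplication by $\lambda\in\frakh^*$.

We equip $B_w$ with the form induced from the Bott-Samelson bimodule of a reduced expression. A bimodule with a form is \emph{polarized of index $n$} if it is an orthogonal sum of unshifted $B_u$'s with $\ell(u)\equiv n$ modulo $2$, the form of each $B_u$ being multiplied by a scalar of sign $(-1)^{(n-\ell(u))/2}$.

Let $H_w$ be the standard basis of the Hecke algebra, and let $\uH_w=\sum_xh_{x,w}(v)H_x$ be the Kazhdan-Lusztig basis, with $\uH_s=H_s+v$. Let $F_s$ be the complex $\eps:B_s\to R(1)$, with $B_s$ in degree $0$. Let $F_w$ be the minimal complex of the product of the $F_s$'s along a reduced expression of $w$. The following is proved in \cite[sec.~3, 6]{EW1}.

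\begin{thm}\label{thm:EW}
(a) The graded rank of $\Hom^\bullet(B_x,B_w)$ is $\sum_uh_{u,x}h_{u,w}$. In particular, it vanishes in negative degrees, and in degree $0$ if $x\neq w$.

(b) If $ws<w$ then $B_wB_s\simeq B_w(1)\oplus B_w(-1)$. If $ws>w$ then $B_wB_s$ is polarized of index $\ell(w)+1$. It is the sum of $B_{ws}$ and of some $B_x$'s with $xs<x<w$.

(c) We have $F_w^0=B_w$, and $F_w^i$ is a sum of $B_u(i)$'s with $u<w$ for $i>0$.

(d) Consider the bounded complexes whose minimal complex involves, in each degree $i$, only summands $B_u(k)$ with $k\leqslant i$. This class is stable under left and right multiplication by $F_s$. \qed
\end{thm}

\subsection{The algebra of Soergel modules}\label{sec:E}
Let $\bfS^l$ and $\bfS^r$ be the categories with the same objects as $\bfS$, and with the graded morphism spaces $\bbR\otimes_R\Hom^\bullet$ and $\Hom^\bullet\otimes_R\bbR$ respectively. The duality $D$ acts on both.

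Fix a finite ideal $\Omega$ of $(W,\leqslant)$. Let $E^d(x,w)$ be the space of morphisms $B_x\to B_w$ of degree $d$ in $\bfS^r$. Let $E$ be the graded algebra formed by these spaces for $x,w\in\Omega$. It has the anti-involution $f\mapsto f^*$. We view $E$-modules as covariant functors.

By \cite{So}, \cite{EW2}, the algebra $E$ is graded cellular and quasi-hereditary. Its standard module $\Delta(u)$ is the quotient of $\Hom^\bullet(B_u,-)$ by the maps which factor through lower objects. The graded dimension of $\Delta(u)(B_w)$ is $h_{u,w}$. Cellularity means that, if $f,g$ run over lifts of bases of $\Delta(u)(B_w)$, $\Delta(u)(B_x)$, and $u$ runs over $\Omega$, then the maps $fg^*$ form a basis of $E^\bullet(x,w)$. In particular
\begin{equation}\label{eq:cell}
\text{the composition }\bigoplus_{x<w}E^1(x,w)\otimes E^1(w,x)\to E^2(w,w)\text{ is injective.}
\end{equation}
By \cite{LW} and Theorem \ref{thm:EW}(c), the complex $F_u$ yields a linear projective resolution of $\Delta(u)$. Hence $E$ is Koszul by \cite[thm.~1]{ADL}. In particular, it is quadratic.

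Let $\calZ$ be the structure algebra of the moment graph of $W$, see \cite{KK}, \cite{F}. It acts on Soergel bimodules and commutes with all morphisms. It contains the Schubert classes $\xi^z$, of degree $2\ell(z)$. Set $\bbV(B)=B\otimes_R\bbR$. The class $\xi^z$ acts by zero on $B_w$ unless $z\leqslant w$, and its action on $\bbV(B_z)$ is non-zero. We'll use the following theorem of Patimo \cite{Pa}: the functor $\bbV$ is fully faithful from $\bfS^r$ to graded $\calZ$-modules.

The support filtration in \cite{So} is a filtration of the $E$-module $\bbV$ with subquotients $\Delta(u)(\ell(u))$, one for each $u\in\Omega$. Since $\bbV$ is self-dual, it is tilting, with costandard subquotients $\nabla(u)(-\ell(u))$. An indecomposable summand with highest weight $u$ involves $\Delta(u)(k)$ and $\nabla(u)(k)$ for the same $k$, which forces $u=e$. Thus $\bbV$ is the indecomposable tilting module attached to $e$, and $\End^\bullet_E(\bbV)$ has graded dimension $\sum_{u\in\Omega}v^{2\ell(u)}$.

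\begin{lemma}\label{lem:center}
(a) The center of $E$ is spanned by the $\xi^z$'s. A central element of degree $2k$ which vanishes on $B_z$ for all $z\in\Omega$ of length $k$ is zero.

(b) Any central element of degree $2$ is the left multiplication by some $\lambda\in\frakh^*$.
\end{lemma}

\begin{proof}
The center embeds into $\End^\bullet_E(\bbV)$. The classes $\xi^z$ with $z\in\Omega$ of length $k$ are linearly independent, because only $\xi^z$ is non-zero on $B_z$. Part $(a)$ follows by counting dimensions. Next, the space $E^2(s,s)$ is a line, in which $\lambda\cdot B_s$ is $\langle\lambda,\check\alpha_s\rangle$ times a fixed generator. So $(b)$ follows from $(a)$.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $\tau$ be a graded anti-involution of $E$ which fixes the identity of each $B_x$. Then there are scalars $\eta_x\in\bbR^\times$ such that $\tau(f)=\eta_w\eta_x^{-1}f^*$ for all $f\in E^\bullet(x,w)$.
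\end{prop}

\begin{proof}
Consider the automorphism $\phi(f)=\tau(f)^*$. If $\phi(f)=cf$, then $\phi(f^*)=c^{-1}f^*$, because $\tau$ is an involution. For each $z$, the space $E^{\ell(z)}(e,z)$ is a line, and $E^{2\ell(z)}(z,z)$ is spanned by $ff^*$ for a generator $f$ of this line. Hence $\phi$ is trivial on $E^{2\ell(z)}(z,z)$. By Lemma \ref{lem:center}(a), it is trivial on the center.

Since $\phi$ fixes the idempotents and the grading, twisting by $\phi$ preserves the standard, costandard and indecomposable tilting modules. In particular it preserves $\bbV$. So there are graded linear automorphisms $g_x$ of $\bbV(B_x)$ such that $\phi(f)=g_wfg_x^{-1}$ for all $f\in E^\bullet(x,w)$. Taking $f$ central, we see that $g_x$ commutes with $\calZ$. By Patimo's theorem and Theorem \ref{thm:EW}(a), it is a scalar $\eta_x$.
\end{proof}

\section{The category $\bfO$ of a Coxeter group}\label{sec:3}

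\subsection{Koszul duality}
Set $\bfD=\bfK^b(\bfS^l)$. This triangulated category has the duality $D$ and a compatible right action of $\bfS$. The right multiplication by $\lambda\in\frakh^*$ is a natural transformation $M\to M(2)$, which we denote by $\lambda$.

The following is the main theorem of \cite{RV}, for our self-dual realization. See \cite{BGS}, \cite{BY}, \cite{AMRW} for the crystallographic case.

\begin{thm}\label{thm:RV}
There is an equivalence of triangulated categories $\kappa:\bfD\to\bfK^b(\bfS^r)$ such that $\kappa\circ(1)\simeq(-1)[1]\circ\kappa$, $\kappa(F_w)\simeq F_w$ and $\kappa(DF_w)\simeq DF_w$. \qed
\end{thm}

A complex over $\bfS^r$ is \emph{linear} if its term of degree $j$ is a sum of $B_x(j)$'s for all $j$. By Theorem \ref{thm:EW}(a), the linear complexes form the heart of a bounded $t$-structure. Let $\bfO\subset\bfD$ be the inverse image of this heart by $\kappa$. It is an abelian category of finite length, whose simple objects are the shifts $L_x(k)$ of the objects $L_x=\kappa^{-1}(B_x)$.

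By Theorem \ref{thm:EW}(c), the objects $F_w$, $DF_w$ belong to $\bfO$. Further, by induction on $w$, the aisle $\bfD^{\leqslant 0}$ is generated under extensions by the $F_w(k)[n]$ with $n\geqslant 0$, and $\bfD^{\geqslant 0}$ by the $DF_w(k)[n]$ with $n\leqslant 0$. So $D$ preserves $\bfO$. The category $\bfO$ is a graded highest weight category with standard objects $F_w$ and costandard objects $DF_w$, see \cite{LW}, \cite{ARV}. The object $L_w$ is the top of $F_w$ and the socle of $DF_w$. Hence $DL_w\simeq L_w$.

If $ws>w$ we have a triangle $F_{ws}\to F_wB_s\to F_w(1)$, and $F_{ws}B_s\simeq F_wB_s(-1)$. Applying $D$, we get similar formulas for $DF_w$. Therefore $\bfS$ acts on $\bfO$ by exact functors. We write $\theta_yM=MB_y$, and we call $\theta_y$ a \emph{projective functor}. Since $L_e=R$, the category $\bfO$ contains $\bfS^l$. The objects $B_y=\theta_yL_e$ are its indecomposable tilting objects.

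We identify the Grothendieck group of $\bfO$ with the Hecke algebra, so that $[F_w]=H_w$ and $[M(1)]=v[M]$. Then $[MB_y]=[M]\,\uH_y$. Theorem \ref{thm:RV} yields
\begin{equation}\label{eq:C}
[L_w]=C_w:=\sum_xh_{x,w}(-v^{-1})H_x.
\end{equation}

\subsection{Multiplicity spaces}
For $M\in\bfO$ we write
$$\kappa(M)^j=\bigoplus_xV^x(M)^j\otimes B_x(j).$$
This defines exact functors $V^x$ from $\bfO$ to graded vector spaces. The dimension of $V^x(M)^j$ is the multiplicity of $L_x(-j)$ in $M$. The \emph{degrees} of $M$ are the integers $j$ such that $\kappa(M)^j\neq 0$.

The stupid truncations of $\kappa(M)$ give a functorial filtration by subobjects $M_{\geqslant j}\subset M$. Its subquotients are $\gr_jM=\bigoplus_xV^x(M)^j\otimes L_x(-j)$. We call it the \emph{weight filtration}.

Fix an isomorphism $L_x\simeq DL_x$ for each $x$. It yields a natural perfect pairing between $V^x(M)^j$ and $V^x(DM)^{-j}$. The space $V^x(B_x)$ is a line, so it has no non-degenerate antisymmetric form. Hence the chosen isomorphism is symmetric. Thus a form on $M$ yields a form on each $V^x(M)$, for which the weights $\lambda\in\frakh^*$ act by self-adjoint operators of degree $2$.

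Unless specified otherwise, we normalize the form on $L_x$ so that $V^x(B_x)$ is positive.

\subsection{Wall-crossing}\label{sec:wall}
Fix $s\in S$. We use \eqref{eq:C} and the multiplication rule for $C_w\uH_s$. If $ws<w$, then $L_wB_s=0$. If $ws>w$, then $L_wB_s$ has degrees $-1,0,1$, with
$$\gr_{-1}\simeq L_w(1),\qquad
\gr_0=\bigoplus_{xs<x}U_{x,w}\otimes L_x,\qquad
\gr_1\simeq L_w(-1).$$
Here $U_{x,w}=V^x(L_wB_s)$. It is a line for $x=ws$, and it is zero unless $x=ws$ or $x<w$. The maps $\eps:L_wB_s\to L_w(1)$ and $\eps^*:L_w(-1)\to L_wB_s$ are non-zero by adjunction. So they give the isomorphisms above.

\begin{lemma}\label{lem:theta}
Let $N\in\bfO$ be an object with a form.

(a) If $xs<x$, there is an isomorphism
$$V^x(NB_s)\simeq\bigoplus_{ws>w}U_{x,w}\otimes V^w(N)$$
which is natural in $N$ and compatible with the forms. A weight $\mu$ fixed by $s$ acts on the right hand side by $1\otimes\mu$.

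(b) If $xs>x$, set $H=V^x(N)$. There are isomorphisms $V^x(NB_s)^j\simeq H^{j-1}\oplus H^{j+1}$ such that, for all $\lambda\in\frakh^*$,
\begin{align*}
\lambda(a,k)&=\bigl(\lambda a+\langle\lambda,\check\alpha_s\rangle k,\ (s\lambda)k\bigr),\\
\langle(a,k),(a',k')\rangle&=\langle a,\alpha_sa'\rangle+\langle a,k'\rangle+\langle k,a'\rangle.
\end{align*}
\end{lemma}

\begin{proof}
If $xs<x$, then $V^x((\gr_jN)B_s)$ lies in degree $j$. So the weight filtration of $N$ yields a canonical isomorphism $V^x(NB_s)^j=V^x((\gr_jN)B_s)$. By \eqref{eq:dot}, the weight $\mu$ acts on $NB_s$ through its action on $N$. This proves $(a)$.

If $xs>x$, only $\gr_{j+1}N$ and $\gr_{j-1}N$ contribute to $V^x(NB_s)^j$. Set $K^j=V^x(N_{\geqslant j+1}B_s)^j$. The map $\eps$ identifies $K^j$ with $H^{j+1}$, and $\eps^*$ identifies $H^{j-1}$ with a complement of $K^j$. Both subspaces are natural in $N$. The subobjects $N_{\geqslant j+1}$ and $N_{\geqslant -j+1}$ are orthogonal, hence so are $K^j$ and $K^{-j}$. The formulas now follow from \eqref{eq:dot}.
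\end{proof}

\subsection{The main result}
We equip $\theta_yL_z=L_zB_y$ with the product of the forms on $L_z$ and $B_y$. The main result of this paper is the following.

\begin{thm}\label{thm:main}
Let $x,y,z\in W$. Any regular dominant weight $\lambda$ polarizes the space $V^x(L_zB_y)$ with index $\ell(z)+\ell(y)-\ell(x)$.
\end{thm}

The space attached to the Bruhat interval $[x,y]$ is $V^x(B_y)$. It is the case $z=e$ of the theorem.

\section{The signs of the wall-crossing functors}\label{sec:4}

In this section we prove the case $y=s$ of Theorem \ref{thm:main} for $xs<x$.

\begin{thm}\label{thm:sign}
Assume that $ws>w$ and $xs<x$. The form on $U_{x,w}=V^x(L_wB_s)$ is definite of sign $(-1)^{(\ell(w)+1-\ell(x))/2}$.
\end{thm}

Fix a finite ideal $\Omega\subset W$ which contains $ws$ and all elements of length $\leqslant 3$. Let $\bfO_\Omega$ be the Serre subcategory of $\bfO$ generated by the $L_u(k)$'s with $u\in\Omega$. Let $E$ be as in Section \ref{sec:E}. From now on, in this section, the pair $(w,s)$ is any pair such that $w<ws\in\Omega$.

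\subsection{Comparison of the dualities}
Let $M\in\bfO_\Omega$. The differential of $\kappa(M)$ consists of maps
$$\partial:V^x(M)^j\to V^u(M)^{j+1}\otimes E^1(x,u).$$
Contracting with a linear form $\xi$ on $E^1(x,u)$, we get an operator $\partial_\xi:V^x(M)\to V^u(M)$. These operators identify $\bfO_\Omega$ with the category of finite dimensional graded modules over the quadratic dual $E^!$ of $E$. The algebra $E^!$ is the algebra of natural transformations between the functors $V^x$.

Since $V^x(DM)$ is dual to $V^x(M)$, the transposition of natural transformations is a graded anti-involution of $E^!$. As $E$ is quadratic, we get a graded anti-involution $\tau$ of $E$ which fixes the idempotents. By definition, if $M$ has a form then the adjoint of $\partial_\xi$ is $\partial_{\xi\circ\tau}$.

Rescaling the forms on the simple objects multiplies $\tau$ on $E^1(x,u)$ by the ratio of the two scalars. So Proposition \ref{prop:rigid} allows us to rescale these forms in such a way that
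\begin{equation}\label{eq:gauge}
\tau(f)=f^*\quad\text{for all }f\in E.
\end{equation}
We use this normalization until the last step of the proof of Theorem \ref{thm:sign}.

\subsection{Monodromy}
The following construction is the monodromy of \cite{AMRW}, in the case of linear complexes. By Theorem \ref{thm:EW}(a), a morphism of degree $1$ between unshifted $B_x$'s has a unique lift from $\bfS^r$ to $\bfS$. So the differential of $\kappa(M)$ has a canonical lift $\tilde\partial$ to bimodules. Since $\partial^2=0$, we have
$$\tilde\partial^2\in\bigoplus_{x,j}\Hom\bigl(V^x(M)^j,V^x(M)^{j+2}\bigr)\otimes\frakh^*,$$
where $\frakh^*$ acts by right multiplication.

Fix $\eta\in\frakh$ such that $\langle\alpha_t,\eta\rangle=1$ for all $t\in S$. Evaluating $\tilde\partial^2$ at $\eta$, we get an operator $m$ of degree $2$ on each $V^x(M)$. It commutes with $\partial$, because $\tilde\partial^2$ commutes with $\tilde\partial$ and the morphism spaces are free over $R$. Thus $m$ is a natural transformation $M\to M(2)$.

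\begin{lemma}\label{lem:mono}
There is a weight $\lambda_0\in\frakh^*$ such that $m=\lambda_0$ on $L_wB_s$ for all pairs $(w,s)$ with $w<ws\in\Omega$.
\end{lemma}

\begin{proof}
The restriction of $m$ to the objects $B_u\in\bfS^l\subset\bfO$, with $u\in\Omega$, is a central element of degree $2$ of their endomorphism algebra. By Lemma \ref{lem:center}(b), with left and right exchanged, it is the right multiplication by a weight $\lambda_0$. Now $L_wB_s$ is a subquotient of $B_wB_s$, which is a sum of such $B_u$'s.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sign}}
Set $N=L_wB_s$ and $\sigma(x)=(-1)^{(\ell(w)+1-\ell(x))/2}$. Let $p\in V^w(N)^{-1}$ and $p'\in V^w(N)^1$ be given by $\eps(p)=1$ and $p'=\eps^*(1)$. Then $\langle p,p'\rangle=1$. Choose an orthogonal basis $(u_{x,i})$ of each $U_{x,w}$, with $\langle u_{x,i},u_{x,i}\rangle=\sigma_{x,i}=\pm1$. We write
$$\partial p=\sum_{x,i}u_{x,i}\otimes a_{x,i},\qquad a_{x,i}\in E^1(w,x).$$
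For each $x$, the $a_{x,i}$'s are linearly independent. Indeed, a linear relation would give a non-zero morphism $N\to L_x$, whereas $\Hom(L_wB_s,L_x)=\Hom(L_w,L_xB_s)=0$.

By \eqref{eq:gauge}, we have $\partial u_{x,i}=\sigma_{x,i}\,p'\otimes a_{x,i}^*$. Since $\partial^2p=0$, the non-zero tensor
$$\rho=\sum_{x,i}\sigma_{x,i}\,a_{x,i}^*\otimes a_{x,i}$$
belongs to the kernel of the composition map
\begin{equation}\label{eq:comp}
\bigoplus_{x<w\text{ or }x=ws}E^1(x,w)\otimes E^1(w,x)\to E^2(w,w).
\end{equation}
This kernel has dimension at most $1$, by \eqref{eq:cell} and because $E^1(w,ws)$ is a line.

Now we construct another element of the kernel. By Theorem \ref{thm:EW}(b), the bimodule $B_wB_s$ is an orthogonal sum of $B_x$'s whose forms are multiplied by $\sigma(x)$. Let $b_{x,j}\in E^1(w,x)$ be the components of $\eps^*:B_w(-1)\to B_wB_s$. The tensor
$$\rho'=\sum_{x,j}\sigma(x)\,b_{x,j}^*\otimes b_{x,j}$$
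is non-zero, because $\eps^*\neq 0$ and the sign is constant for each $x$. Its composition in $\bfS$ is $\eps\eps^*=B_w\cdot\alpha_s$, which vanishes in $\bfS^r$. So $\rho'$ spans the kernel of \eqref{eq:comp}, and $\rho=c\rho'$ for some $c=c(w,s)\in\bbR^\times$. For each $x$, this gives
$$\sum_i\sigma_{x,i}\,a_{x,i}\otimes a_{x,i}=c\,\sigma(x)\sum_jb_{x,j}\otimes b_{x,j}.$$
The right hand side is semi-definite and the $a_{x,i}$'s are linearly independent. Hence
\begin{equation}\label{eq:definite}
U_{x,w}\text{ is definite of sign }\sgn(c(w,s))\,\sigma(x).
\end{equation}

Next we compute $c(w,s)$. The composition of $\rho$ in $\bfS$ is $c\,B_w\cdot\alpha_s$. Therefore $mp=c\,p'$. On the other hand, weights act by zero on the simple object $L_w$. So \eqref{eq:dot} yields $\lambda_0p=\langle\lambda_0,\check\alpha_s\rangle p'$. By Lemma \ref{lem:mono}, the scalar $c(w,s)=\langle\lambda_0,\check\alpha_s\rangle$ does not depend on $w$. Let $c_s$ be its sign.

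Finally, we return to our usual normalization. Let $\gamma_u$ be the sign of the line $V^u(B_u)$ in the normalization \eqref{eq:gauge}. Lemma \ref{lem:theta}(a) gives
$$V^{ws}(B_{ws})=V^{ws}(B_wB_s)=U_{ws,w}\otimes V^w(B_w).$$
So $\gamma_{ws}=c_s\gamma_w$ by \eqref{eq:definite}. For $r$ as in \eqref{eq:r}, the braid relation $rsr=srs$ implies that $c_s=c_r$. Hence $\gamma_u=\gamma_e\,c_r^{\ell(u)}$ for all $u\in\Omega$.

The usual normalization is obtained by multiplying the form on each $L_u$ by $\gamma_u$. This multiplies the form on $U_{x,w}$ by $\gamma_x\gamma_w$. If $U_{x,w}\neq 0$ then $\ell(x)-\ell(w)$ is odd, so $\gamma_x\gamma_w=c_r$. By \eqref{eq:definite}, the resulting sign is $\sigma(x)$. \qed

\section{Proof of the main theorem}\label{sec:5}

Fix $z\in W$. For $B\in\bfS$ we abbreviate $M_x(B)=V^x(L_zB)$. This functor is additive and compatible with forms. It takes the left multiplication by a weight to zero, because weights act by zero on $L_z$.

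\subsection{Factorization of the Lefschetz operator}
Let $\mathcal C_y$ be the set of weights $\lambda$ such that $\langle\lambda,\check\beta\rangle>0$ for each positive root $\beta$ with $y(\beta)<0$.

Part $(a)$ of the next lemma is the factorization used in \cite{EW1}, \cite{Wi}, \cite{EW3}. We give a proof because we need the singular version $(b)$. For $ys<y$, let $G_{y,s}$ be the minimal complex of $F_{ys}B_s$. The bimodule $B_y$ is a summand of $G_{y,s}^0$, because it occurs in $F_{ys}B_s$ only in degree $0$.

\begin{lemma}\label{lem:fact}
In each of the cases below, there is a bimodule $P$, polarized of index $\ell(y)-1$, whose summands $B_u$ satisfy $u<y$, and a morphism $d:B_y\to P(1)$ such that
$$d^*d=B_y\cdot\lambda-(y\lambda)\cdot B_y.$$

(a) The weight $\lambda$ belongs to $\mathcal C_y$. Then we can assume that the differential $B_y\to F_y^1$ factors through $d$.

(b) We have $ys<y$ and $\lambda$ is $s$-singular. Then we can assume that the differential $B_y\to G^1_{y,s}$ factors through $d$, and that $us<u$ for each summand $B_u$ of $P$.
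\end{lemma}

\begin{proof}
We argue by induction on $y$. For $y=e$ we take $P=0$. Let $y'=ys<y$ and $c=\langle\lambda,\check\alpha_s\rangle$. We have $c>0$ in case $(a)$ and $c=0$ in case $(b)$. In both cases $s\lambda\in\mathcal C_{y'}$. Let $P'$, $d'$ be given by part $(a)$ for $y'$ and $s\lambda$.

In case $(a)$, set $X=P'B_s\oplus B_{y'}$, the form on $B_{y'}$ being multiplied by $c$, and let $\delta=(d'B_s,\eps)$. In case $(b)$, set $X=P'B_s$ and $\delta=d'B_s$. In both cases $\delta$ is a morphism $B_{y'}B_s\to X(1)$, and \eqref{eq:dot} gives
$$\delta^*\delta=B_{y'}B_s\cdot\lambda-(y\lambda)\cdot B_{y'}B_s.$$

Write $P'=P^\uparrow\oplus P^\downarrow$, where the summands $B_u$ of $P^\uparrow$ satisfy $us>u$, and those of $P^\downarrow$ satisfy $us<u$. Set $P=P^\uparrow B_s\oplus B_{y'}$ in case $(a)$, and $P=P^\uparrow B_s$ in case $(b)$. By Theorem \ref{thm:EW}(b), it is polarized of index $\ell(y)-1$, and its summands are as required. We have an orthogonal decomposition
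$$X=P\oplus P^\downarrow B_s,\qquad P^\downarrow B_s\simeq P^\downarrow(1)\oplus P^\downarrow(-1).$$

Let $\iota:B_y\to B_{y'}B_s$ be the inclusion, and let $d$ be the component of $\delta\iota$ in $P(1)$. By Theorem \ref{thm:EW}(a), the component of $\delta\iota$ in $P^\downarrow(-1)(1)=P^\downarrow$ is zero, and the summand $P^\downarrow(1)$ of $X$ is isotropic. Hence $d^*d=\iota^*\delta^*\delta\iota$. This proves the formula.

Let $G$ be the minimal complex of $F_{y'}F_s$ in case $(a)$, and of $F_{y'}B_s$ in case $(b)$. So $G$ is $F_y$ or $G_{y,s}$. The first differential of $F_{y'}F_s$, resp.\ of $F_{y'}B_s$, factors through $\delta$. Since $G$ is a direct summand of this complex, its differential $B_y\to G^1$ is of the form $q\delta\iota$ for some morphism $q:X(1)\to G^1$. By Theorem \ref{thm:EW}(d), the summands $B_u(k)$ of $G^1$ satisfy $k\leqslant 1$. So $q$ vanishes on $P^\downarrow(2)$, and $q\delta\iota$ factors through $d$.
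\end{proof}

\subsection{Weak Lefschetz}
We regard $L_zF_y$ as a complex of objects of $\bfO$.

\begin{lemma}\label{lem:inj}
The map $M_x(d)$ is injective in negative degrees for all $x$ in case $(a)$ of Lemma \ref{lem:fact}, and for all $x$ with $xs<x$ in case $(b)$.
\end{lemma}

\begin{proof}
Consider the bounded complexes $C$ over $\bfO$ such that the degrees of $H^i(C)$ are $\geqslant -i$ for all $i$. We claim that this class is stable under $C\mapsto CF_s$. Since $\bfS$ acts by exact functors, it is enough to check this for a simple object $L_w$ placed in degree $0$. If $ws<w$, the cohomology of $L_wF_s$ is $H^1=L_w(1)$, which has degree $-1$. If $ws>w$, it is $H^0=\Ker\eps$, which has degrees $0$ and $1$. This proves the claim. It follows that the degrees of $H^0(L_zF_u)$ are $\geqslant 0$ for all $u$.

In case $(a)$, the kernel of $M_x(d)$ is contained in $V^x(H^0(L_zF_y))$, and we are done. In case $(b)$, it is contained in
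$$V^x\bigl(H^0(L_zG_{y,s})\bigr)=V^x\bigl(H^0(L_zF_{ys})\,B_s\bigr).$$
If $xs<x$, this space lies in degrees $\geqslant 0$ by Lemma \ref{lem:theta}(a).
\end{proof}

\subsection{The induction}
We prove the following statements by induction on $y$. The first one is Theorem \ref{thm:main}.
\begin{itemize}
\item[$A(y)$] For all $x$, any regular dominant weight polarizes $M_x(B_y)$ with index $\ell(z)+\ell(y)-\ell(x)$.
\item[$A'(y)$] If $ys<y$ and $xs<x$, any $s$-singular weight polarizes $M_x(B_y)$ with the same index.
\end{itemize}
The case $y=e$ is obvious. Assume that both statements hold for all $u<y$. Fix $s$ with $y'=ys<y$, and fix an $s$-singular weight $\mu$. Set $N=L_zB_{y'}$.

\smallskip
\noindent\emph{Step 1: any regular dominant weight $\lambda$ satisfies hard Lefschetz on $M_x(B_y)$.}

Let $P$, $d$ be as in Lemma \ref{lem:fact}(a). The statements $A(u)$ for $u<y$ imply that $\lambda$ polarizes $M_x(P)$, with index $\ell(z)+\ell(y)-1-\ell(x)$. The map $M_x(d)$ commutes with $\lambda$, and $M_x(d)^*M_x(d)=\lambda$. So the claim follows from Lemmas \ref{lem:weak} and \ref{lem:inj}.

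The regular dominant weights form a convex set. So, for each $x$, it is now enough to prove $A(y)$ for one of them.

\smallskip
\noindent\emph{Step 2: if $xs<x$, then $\mu$ satisfies hard Lefschetz on $M_x(B_y)$.}

The proof is the same, using Lemma \ref{lem:fact}(b). Each summand $B_u$ of $P$ satisfies $us<u<y$. So $\mu$ polarizes $M_x(P)$ by $A'(u)$.

\smallskip
\noindent\emph{Step 3: if $ws>w$, then $\mu$ polarizes $V^w(N)$ with index $\ell(z)+\ell(y')-\ell(w)$.}

Set $x=ws$. The summands $B_u$ of $B_{y'}B_s$ satisfy $us<u\leqslant y$. So $\mu$ satisfies hard Lefschetz on $M_x(B_{y'}B_s)=V^x(NB_s)$, by Step 2 and $A'(u)$ for $u<y$. By Lemma \ref{lem:theta}(a), the $\bbR[\mu]$-module $V^w(N)$ is a direct summand of this space, because $U_{ws,w}\neq 0$. Hence $\mu$ satisfies hard Lefschetz on $V^w(N)$. Joining $\mu$ to a regular dominant weight by a segment, we deduce the claim from $A(y')$.

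\smallskip
\noindent\emph{Step 4: the case $xs<x$.}

By Theorem \ref{thm:sign}, the space $U_{x,w}$ with the zero operator is polarized with index $\ell(w)+1-\ell(x)$. So Lemma \ref{lem:theta}(a) and Step 3 imply that $\mu$ polarizes $V^x(NB_s)$ with index
$$\bigl(\ell(w)+1-\ell(x)\bigr)+\bigl(\ell(z)+\ell(y')-\ell(w)\bigr)=\ell(z)+\ell(y)-\ell(x).$$
The space $M_x(B_y)$ is an orthogonal summand of $V^x(NB_s)$, stable under all weights. So $\mu$ polarizes it. Since $s$ and $\mu$ are arbitrary, this proves $A'(y)$. Any regular dominant weight close enough to $\mu$ also polarizes $M_x(B_y)$. By Step 1, this proves $A(y)$ for such $x$.

\smallskip
\noindent\emph{Step 5: the case $xs>x$.}

Set $H=V^x(N)$. Fix a regular dominant weight $\nu$ with $\langle\nu,\check\alpha_s\rangle=1$, and set $\lambda=\mu+c\nu$ with $c>0$. In Lemma \ref{lem:theta}(b), we use the coordinates $(a,b)$ with $b=ck$, and we multiply the form by $c$. The operator $\lambda$ and the form on $V^x(NB_s)$ become
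$$(a,b)\mapsto\bigl(\lambda a+b,\ (s\lambda)b\bigr),\qquad
c\,\langle a,\alpha_sa'\rangle+\langle a,b'\rangle+\langle b,a'\rangle.$$
At $c=0$, this Lefschetz space is the tensor product of $(H,\mu)$ with the two-dimensional space which is polarized with index $1$. By Step 3, it is polarized with index $\ell(z)+\ell(y)-\ell(x)$. So $\lambda$ polarizes $V^x(NB_s)$ for small $c>0$. Hence it polarizes the orthogonal summand $M_x(B_y)$. By Step 1, this proves $A(y)$ for such $x$.

\smallskip
The theorem is proved. \qed

\begin{rk}
The only properties of $\bfO$ used in this section are the weight filtration, the duality, the exact action of $\bfS$, the description of $L_wB_s$ in Section \ref{sec:wall}, and Theorem \ref{thm:sign}. So, in any module category over $\bfS$ with these features, the Hodge-Riemann relations for the wall-crossing functors imply them for all projective functors.
\end{rk}

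\section{Applications to Kazhdan-Lusztig polynomials}\label{sec:6}

\subsection{Projective functors}
Since the functors $V^x$ detect isomorphisms, Theorem \ref{thm:main} has the following consequence.

\begin{cor}
Let $M$ be a direct summand of $\theta_yL_z$, for instance an indecomposable tilting object. For any regular dominant weight $\lambda$ and any $j\geqslant 0$, the map $\lambda^j$ induces an isomorphism $\gr_{-j}M\to(\gr_jM)(2j)$. In other words, the weight filtration of $M$ is the monodromy filtration of $\lambda$. \qed
\end{cor}

Define Laurent polynomials $a^x_{z,y}$ by $C_z\,\uH_y=\sum_xa^x_{z,y}\,C_x$. By \eqref{eq:C}, they are the graded dimensions of the spaces $V^x(L_zB_y)$. The positivity of their coefficients was proved in \cite{DL} for finite groups, and it follows from \cite{RV} in general. Hard Lefschetz gives more.

\begin{cor}
In any Coxeter group, each $a^x_{z,y}$ is a sum of quantum integers $v^{k}+v^{k-2}+\dots+v^{-k}$ with $k\equiv\ell(x)+\ell(y)+\ell(z)$ modulo $2$. \qed
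\end{cor}

\subsection{The $Z$-polynomial of a Bruhat interval}
Let $P_{x,y}$ and $Q_{x,y}$ be the Kazhdan-Lusztig polynomials and the inverse ones. They satisfy
$$h_{x,y}=v^{\ell(y)-\ell(x)}P_{x,y}(v^{-2}),\qquad
\sum_u(-1)^{\ell(u)-\ell(x)}Q_{x,u}P_{u,y}=\delta_{x,y}.$$
Fix $x\leqslant y$ and set $n=\ell(y)-\ell(x)$. Following \cite{Pr}, the \emph{$Z$-polynomial} of $[x,y]$ is
$$Z_{x,y}(q)=\sum_{x\leqslant u\leqslant y}q^{\ell(u)-\ell(x)}\,Q_{x,u}(q^{-1})\,P_{u,y}(q).$$
Let $Z_i$, $P_i$, $Q_i$ be the coefficients of $q^i$ in $Z_{x,y}$, $P_{x,y}$, $Q_{x,y}$.

\begin{cor}
For any Bruhat interval in any Coxeter group, we have $Z_i=Z_{n-i}$ for all $i$, and
$$Z_i-Z_{i-1}\geqslant\max(P_i,Q_i)\geqslant 0\quad\text{for }0\leqslant i\leqslant n/2.$$
In particular, the polynomial $Z_{x,y}$ is unimodal.
\end{cor}

\begin{proof}
Inverting \eqref{eq:C}, we get $H_u=\sum_xv^{\ell(x)-\ell(u)}Q_{x,u}(v^2)\,C_x$. Since $[B_y]=\uH_y$, we deduce that
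$$\sum_j\dim V^x(B_y)^j\,v^j=v^{-n}Z_{x,y}(v^2).$$
This gives the symmetry. Fix a regular dominant weight $\lambda$. By Theorem \ref{thm:main}, the kernel of $\lambda$ on $V^x(B_y)^{n-2i}$ has dimension $Z_i-Z_{i-1}$ for $i\leqslant n/2$.

The weight $\lambda$ acts by zero on each standard object, because $\End^\bullet(F_u)=\bbR$. The object $F_y$ is a subobject of $B_y$. So $V^x(F_y)^{n-2i}$ is a subspace of the kernel, of dimension $Q_i$.

Next, the space $\Hom(F_x,B_y(n-2i))$ has dimension $P_i$, because $B_y$ is tilting and self-dual with class $\uH_y$. Evaluation on the line $V^x(F_x)$ embeds it into $V^x(B_y)^{n-2i}$, because $L_x$ is the top of $F_x$. Its image is again contained in the kernel of $\lambda$.
\end{proof}

\end{document}
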